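# Pointwise order, Goldstone asymptotics and site monotonicity for the spin O(N) model

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lees and Taggi proved that the two-point function of the spin O(N) model on the torus, in dimension $d\ge3$, is uniformly positive on part of the torus at sufficiently low temperature. We prove uniform positivity on the whole torus whenever there is long-range order. For $N\ge2$ we determine the asymptotics in every infinite-volume limit, throughout the ordered phase: $G(x)-M\sim c|x|^{2-d}$ with $c>0$. We also prove the Messager–Miracle-Solé inequalities for every $N\ge2$: at all sites at low temperature, and at all but finitely many sites in the whole ordered phase. A key step is that every periodic Gibbs state is reflection positive in the diagonal hyperplanes.

## 1. Introduction

### Setting

Fix $d\ge3$, $N\ge1$ and $\beta>0$, and put $T=N/\beta$. For even $L\ge4$, let $\langle\cdot\rangle_L$ be the probability measure on spins $\sigma_x\in\mathbb S^{N-1}$, $x\in\mathbb Z^d/L\mathbb Z^d$, with density proportional to $\exp(\beta\sum_{x\sim y}\sigma_x\cdot\sigma_y)$. Sites are represented in $(-L/2,L/2]^d$. Set
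$$G_L(x)=\langle\sigma_0\cdot\sigma_x\rangle_L,\qquad M_L=L^{-d}\sum_xG_L(x).$$
A *torus state* is a weak limit $\langle\cdot\rangle$ of these measures along a sequence of even $L\to\infty$. It is a translation-invariant Gibbs state with cubic symmetry. We write $G(x)=\langle\sigma_0\cdot\sigma_x\rangle$.

Momenta $k$ lie in the torus $\mathbb B=[-\pi,\pi]^d$, and integrals over tori use normalised Haar measure. Put
$$t(a)=2-2\cos a,\qquad \varepsilon(k)=\sum_jt(k_j),\qquad g_u(x)=\int\frac{e^{ik\cdot x}}{u+\varepsilon(k)}\,dk,\qquad g=g_0 .$$
Then $g(x)\sim a_d|x|^{2-d}$, where $a_d=\Gamma(d/2-1)/(4\pi^{d/2})$. Let
$$\mathcal V=\{\pm e_i\}\cup\{\pm e_i\pm e_j:i\ne j\},\qquad \nabla_vF(x)=F(x+v)-F(x).$$
The Messager–Miracle-Solé (MMS) inequalities for the two-point function state that $G(x)\ge G(x+v)$ whenever $v\in\mathcal V$ and $v\cdot x\ge0$.

Constants $c,C$ depend only on $d$ and on any indicated parameters.

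### Previous results

**Positivity.** Fröhlich, Simon and Spencer [FSS] proved $\liminf M_L\ge1-Tg(0)$. Lees and Taggi [LT1] proved that $G_L(x)$ is uniformly positive for $|x|_\infty<L/8$ when $\beta$ is large. In [LT2] they showed that $\liminf M_L>0$ gives uniform positivity along macroscopic segments of the axes. Their bound off the axes needs $M_L$ close to $1$. The elementary bound $G_L\ge2M_L-1$ needs $M_L>1/2$.

**Monotonicity.** The MMS inequalities are classical for $N=1,2$ [MMS, H]. For general $N$, [LT1, LT2] prove that $G_L(x)\le G_L(x_ie_i)$, and that the *sum* $G_L(y+ne_i)+G_L(ne_i)$, with $y_i=0$, is non-increasing in $n\in(0,L/2]$.

**Asymptotics.** At sufficiently low temperature, [BFLLS] proves inverse-power decay for the three-dimensional XY model. Goldstone asymptotics were obtained by Balaban and O'Carroll [BO] for $N$-vector models, and by Dario and Wu [DW] for the Villain model. Both use multiscale methods that need very large $\beta$. Giuliani and Ott [GO] proved that the low-temperature series for O(N) correlations are asymptotic.

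**Isotropy.** Qiu [Q] recently showed, for $d=3$, that axial and diagonal reflection positivity force subsequential scaling limits of $G$ to be rotation invariant. For general $N$ he constructs a particular Gibbs state with these positivity properties. His limits are normalised by the susceptibility of a box, so in the ordered phase they do not see the decaying part of $G$.

### New results

**Theorem 1 (positivity on the whole torus).** For all $N\ge1$, $\beta>0$ and $x\ne0$,
$$|G_L(x)-M_L|\le CT\,\frac{\log(1+|x|)}{|x|}.\tag{1}$$
For every $m>0$ there is $c(d,N,\beta,m)>0$ such that
$$M_L\ge m\quad\Longrightarrow\quad \min_xG_L(x)\ge c(d,N,\beta,m).$$
Along any sequence defining a torus state, $M_L\to M:=\lim_{|x|\to\infty}G(x)$ and $\max_x|G_L(x)-G(x)|\to0$.

Thus uniform pointwise positivity is equivalent to long-range order.

**Theorem 2 (asymptotics).** For every $N\ge1$, $\beta>0$ and every torus state, there is a positive measure $\rho$ on $[0,\infty)$ such that
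$$G(x)=M+\int g_u(x)\,\rho(du)+E(x),\qquad|\nabla_v^nE(x)|\le C_\eta T|x|^{-d-n+\eta}\tag{2}$$
for all $x\ne0$, $v\in\mathcal V$, $n\in\{0,1,2\}$ and $\eta\in(0,1]$. Moreover $|G(x)-M|\le CT|x|^{2-d}$, and $A=\rho(\{0\})$ satisfies
$$\lim_{|x|\to\infty}|x|^{d-2}\big(G(x)-M\big)=a_dA,\qquad\frac{(N-1)M}{\beta}\le A\le\frac N\beta.\tag{3}$$
In particular, $A>0$ whenever $N\ge2$ and $M>0$.

**Theorem 3 (MMS inequalities).** Let $N\ge2$. Every torus state satisfies
$$G(x)>G(x+v)>M\qquad(v\in\mathcal V,\ v\cdot x\ge0)$$
in each of the following cases:

- (a) $M>0$ and $|x|\ge C/M$;
- (b) $T\le T_0(d)$, for all $x\in\mathbb Z^d$;
- (c) $T\le\tau<1/g(0)$ and $N\ge N_0(d,\tau)$, for all $x\in\mathbb Z^d$.

In cases (b) and (c), $\min_xG_L(x)-M_L\to0$ as $L\to\infty$.

The last statement is the best possible pointwise bound, since $\min_xG_L\le M_L$. As $N\to\infty$, case (c) exhausts the range in which [FSS] proves order.

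A measure is *periodic* if it is invariant under $p\mathbb Z^d$ for some $p$. It is *reflection positive* (RP) for a reflection $\theta$ if it is $\theta$-invariant and $\langle F\cdot(F\circ\theta)\rangle\ge0$ for all real continuous local functions $F$ of the spins in one closed half-space.

**Theorem 4.** Every periodic Gibbs state is RP for the reflection in every hyperplane $\{v\cdot x=j\}$, with $v\in\mathcal V$ and $j\in\mathbb Z$.

Diagonal reflection positivity is not available on the finite torus. Theorem 4 shows that it holds in the limit, and uses no correlation inequality.

We do not prove the MMS inequalities on finite tori, nor at the finitely many sites left out by (a) at intermediate temperatures.

### Standard inputs

Besides Griffiths' inequalities for the Ising model, we use the following.

1. [FSS, FILS] The torus measure is RP for coordinate reflections through sites and through edges. With $S_L(k)=\sum_xG_L(x)e^{-ik\cdot x}$,
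$$0\le S_L(k)\le T/\varepsilon(k)\quad(k\ne0),\qquad\langle e^{s(\sigma_x^a-\sigma_y^a)}\rangle_L\le e^{s^2/(2\beta)}\quad(x\sim y,\ s\in\mathbb R).\tag{4}$$

2. The variational principle ([Ge, Ch. 15], applied to block spins). For finite $\Lambda$, let
$$\mathcal F_\nu(\Lambda)=D(\nu_\Lambda)-\beta\sum_{x\sim y\text{ in }\Lambda}\nu(\sigma_x\cdot\sigma_y),$$
where $D$ is relative entropy with respect to the product uniform measure. For periodic $\nu$, the density $\phi(\nu)=\lim\mathcal F_\nu(\Lambda)/|\Lambda|$ exists along cubes. It is affine, unchanged by translations, and lower semicontinuous on measures of a fixed period. Its minimisers among periodic measures are exactly the periodic Gibbs states.

## 2. Proof of Theorem 1

For a transverse momentum $q$, put $h_q(n)=\sum_yG_L(n,y)e^{-iq\cdot y}$. Reflection positivity says that the matrices
$$(h_q(i+j))_{0\le i,j\le L/2}\quad\text{and}\quad(h_q(i+j+1))_{0\le i,j<L/2}$$
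are positive semidefinite. So $h_q$ is nonnegative and convex on $\{0,\dots,L\}$. It is symmetric about $L/2$, hence non-increasing up to $L/2$. For $q\neq0$ and $1\le n\le L/2$, (4) gives
$$h_q(n)\le h_q(0)=\frac1L\sum_{k_1}S_L(k_1,q)\le\frac{CT}{|q|},\qquad nh_q(n)\le S_L(0,q)\le\frac{CT}{|q|^2}.$$
It also gives $|L^{1-d}h_0(n)-M_L|\le CTL^{2-d}$. By symmetry we may take $x_1=n=|x|_\infty$. Fourier inversion yields
$$|G_L(x)-M_L|\le CTL^{2-d}+CTL^{1-d}\sum_{q\ne0}\min\Big(\frac1{|q|},\frac1{n|q|^2}\Big)\le CT\frac{\log(1+n)}n,$$
because $d-1\ge2$. This proves (1), and (1) implies the convergence statements.

If $M_L\ge m$, then (1) gives $G_L\ge m/2$ outside a ball whose radius does not depend on $L$. For $x$ inside the ball, condition on all $|\sigma^1_y|$ and on all other components. The signs of $\sigma^1$ then form an Ising ferromagnet with couplings $\beta|\sigma^1_y\sigma^1_z|$. By Griffiths' inequalities, the correlation of the signs at $0$ and $x$ is at least the product of the hyperbolic tangents of the couplings along a shortest path.

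Given all other spins, $|\sigma_y^1|\ge1/2$ has probability at least some $p(d,N,\beta)>0$. Hence
$$G_L(x)\ge\tfrac14\,p^{|x|_1+1}\tanh(\beta/4)^{|x|_1}.\qquad\square$$

## 3. Proof of Theorem 4

**Lemma 5 (unique continuation).** Two Gibbs states with the same marginal on $\{0\le x_1\le1\}$ are equal.

*Proof.* Suppose the states agree on a finite set $\Lambda$ that contains $x$ and all its neighbours except one, $y$. We show that they agree on $\Lambda\cup\{y\}$. The lemma then follows by adding sites one at a time, layer by layer.

By the DLR equation at $x$, the difference of the two marginals on $\Lambda\cup\{y\}$ has the form
$$\exp\Big(\beta\sigma_x\cdot\sum_{z\sim x}\sigma_z\Big)\,d\sigma_x\;\kappa(d\sigma_{\Lambda\setminus x},d\sigma_y),$$
where $\kappa$ is a finite signed measure. For a bounded function $F(\sigma_{\Lambda\setminus x})$, let $\kappa_F$ be the $\sigma_y$-marginal of $F\kappa$. Test the difference against the $\Lambda$-measurable functions
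$$\psi(\sigma_x)\,F\,\exp\Big(-\beta\sigma_x\cdot\sum_{z\sim x,\,z\ne y}\sigma_z\Big),$$
with $\psi$ arbitrary. This gives $\int e^{\beta s\cdot s'}\kappa_F(ds')=0$ for every $s\in\mathbb S^{N-1}$. Integrating against $\kappa_F(ds)$, we get
$$\sum_{j\ge0}\frac{\beta^j}{j!}\Big|\int s^{\otimes j}\,\kappa_F(ds)\Big|^2=0.$$
So all moments of $\kappa_F$ vanish. Thus $\kappa_F=0$ for every $F$, and $\kappa=0$. $\square$

Fix $v\in\mathcal V$. Put $\ell(x)=v\cdot x$, and let $\theta_j$ be the reflection in $\{\ell=j\}$. For $j\in\mathbb Z$ it is an automorphism of $\mathbb Z^d$. Along an edge, $\ell$ changes by at most one.

The next proof uses the fact that replacing a process by a Markov chain does not decrease entropy. Compare [GKS], and the variational selection of a state in [Q].

**Lemma 6 (folding).** Let $\mu$ be a $p\mathbb Z^d$-invariant Gibbs state, and let $n$ be a positive multiple of $2p$. There is a periodic Gibbs state $\nu$ that is RP for $\theta_0$ and agrees with $\mu$ on $\{0\le\ell\le n\}$.

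*Proof.* Let $w=nv/|v|^2\in p\mathbb Z^d$ and $\Gamma=p\mathbb Z^d\cap v^\perp$. Fix a half-open fundamental parallelepiped $P\subset v^\perp$ of $\Gamma$. For an integer $r\ge1$, let $Q$ be the tube of sites whose orthogonal projection on $v^\perp$ lies in $rP$. It is invariant under every $\theta_j$ and under translation by $w$. Its translates by $r\Gamma$ partition $\mathbb Z^d$. Write $Q[a,b]=Q\cap\{a\le\ell\le b\}$.

Define a measure $\lambda$ on the spins in $Q$ as follows. On $Q[0,n]$ it equals $\mu$. Its law on each block $Q[jn,(j+1)n]$ is obtained from this one by successive reflections in the faces $Q[jn,jn]$. The two sides of each face are conditionally independent given that face. This is consistent, because $\theta_{jn}$ fixes its face pointwise.

The measure $\lambda$ is invariant under $\theta_0$ and $\theta_n$, and so under translation by $2w$. Given the spins in $Q[0,0]$, its two halves are independent and have mirror-image laws.

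The two faces of $Q[0,n]$ differ by the translation $w$, which preserves $\mu$. The chain rule for entropy therefore gives
$$\mathcal F_\lambda(Q[0,Kn])=K\mathcal F_\mu(Q[0,n])-(K-1)\mathcal F_\mu(Q[0,0])\le\mathcal F_\mu(Q[0,Kn]).\tag{5}$$
The inequality follows from the $w$-invariance of $\mu$ and from
$$D(\mu_{\Lambda\cup\Lambda'})+D(\mu_{\Lambda\cap\Lambda'})\ge D(\mu_\Lambda)+D(\mu_{\Lambda'}).$$
The energy terms in (5) agree exactly, since no edge jumps over a face.

Place independent copies of $\lambda$ on the tubes $Q+\gamma$, $\gamma\in r\Gamma$. Average the result over translations in $\Gamma/r\Gamma$, and call it $\nu_r$. This measure is invariant under the fixed lattice $\Gamma+2w\mathbb Z$. It is RP for $\theta_0$, being a mixture of measures whose halves are conditionally independent mirror images.

Divide (5) by the volume and let $K\to\infty$. Edges between tubes have density $O(1/r)$. The set $Q[0,Kn-1]$ tiles $\mathbb Z^d$ by translations preserving $\mu$, so by superadditivity its relative entropy per site is at most the relative entropy density of $\mu$. Hence
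$$\phi(\nu_r)\le\phi(\mu)+O(1/r).$$
Any weak limit point $\nu$ of $\nu_r$ is therefore a periodic Gibbs state, and it is RP for $\theta_0$.

Finally, a fixed finite subset of $\{0\le\ell\le n\}$ lies in a single tube for all but a fraction $O(1/r)$ of the translations. So $\nu=\mu$ on that subset. $\square$

*Proof of Theorem 4.* First take $v=e_i$. Lemma 5 shows that the state $\nu$ of Lemma 6 equals $\mu$. Applying this to translates of $\mu$, we find that $\mu$ is RP for every coordinate reflection through sites. Composing two such reflections shows that **every periodic Gibbs state is $2\mathbb Z^d$-invariant**.

Now let $v$ be diagonal, and let $\nu^{(n)}$ be given by Lemma 6. Both $\nu^{(n)}$ and $\mu$ are periodic Gibbs states, so both are $2\mathbb Z^d$-invariant. They agree on $\{0\le\ell\le n\}$. For large $n$, any given finite set can be moved into this slab by an element of $2\mathbb Z^d$. Hence $\nu^{(n)}\to\mu$, and $\mu$ is RP for $\theta_0$. The same applies to translates of $\mu$. $\square$

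## 4. The spectral density

From now on we fix a torus state. By (4) and $d\ge3$,
$$G(x)=M+\int e^{ik\cdot x}S(k)\,dk,\qquad0\le S\le T/\varepsilon.\tag{6}$$
In particular $M\ge1-Tg(0)$. The matching lower bound on $S$ is a version of Mermin's classical Bogoliubov inequality [M].

**Lemma 7.** Almost everywhere, $S\ge(N-1)M/(\beta\varepsilon)$.

*Proof.* We may assume $N\ge2$ and $M>0$. Work on the torus, with $k$ bounded away from $0$. Put
$$V=L^d,\quad U=\beta\sum_{x\sim y}\sigma_x\cdot\sigma_y,\quad m=V^{-1}\sum_x\sigma_x,\quad\hat\sigma=\sum_xe^{ik\cdot x}\sigma_x.$$
For $a<b$, let $R_x^{ab}$ be the infinitesimal rotation with $R^{ab}_x\sigma_x^a=\sigma_x^b$ and $R_x^{ab}\sigma_x^b=-\sigma_x^a$. Suppressing the indices $a,b$, set
$$X=\sum_xe^{-ik\cdot x}R^{ab}_x,\qquad F=\hat\sigma^am^b-\hat\sigma^bm^a.$$
Direct computation gives
$$\sum_{a<b}\langle XF\rangle_L=(N-1)(VM_L-S_L(k)),\qquad\sum_{a<b}|F|^2\le|\hat\sigma|^2|m|^2,$$
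$$-\sum_{a<b}\bar XXU=(N-1)\beta\sum_{x\sim y}|e^{ik\cdot x}-e^{ik\cdot y}|^2\,\sigma_x\cdot\sigma_y\le(N-1)\beta V\varepsilon(k).$$
Integration by parts gives $\langle XF\rangle_L=-\langle F\,XU\rangle_L$. It also gives $\langle|XU|^2\rangle_L=-\langle\bar XXU\rangle_L=O(V)$ and
$$\langle|m|^2|XU|^2\rangle_L=-\langle|m|^2\bar XXU\rangle_L-\langle(\bar X|m|^2)\,XU\rangle_L.$$
The last term is $O(\sqrt V)$, because $\bar X|m|^2$ is bounded. By Cauchy–Schwarz,
$$(N-1)^2(VM_L-S_L(k))^2\le VS_L(k)\big[(N-1)\beta V\varepsilon(k)M_L+O(\sqrt V)\big].$$
Here $S_L(k)=O(1)$ by (4). Divide by $V^2$ and let $L\to\infty$. $\square$

The derivation of spectral representations from reflection positivity is standard; see [ADC]. We need them on individual lines.

For $v=e_1$, write $k=q+av$ with $q=(0,k_2,\dots,k_d)$. For $v=e_1+e_2$, write $k=q+av$ with $q=(b,-b,k_3,\dots,k_d)$. The other directions in $\mathcal V$ follow by cubic symmetry.

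**Lemma 8.** $S$ has a continuous version on $\mathbb B\setminus\{0\}$. On every line $a\mapsto q+av$ that avoids $0$,
$$S(q+av)=\int_{(-1,1)}\frac{1-\lambda^2}{1-2\lambda\cos a+\lambda^2}\,\omega_q(d\lambda)\qquad(a\notin\pi\mathbb Z)\tag{7}$$
for a finite positive measure $\omega_q$. If $v=e_1$, then $\omega_q$ is carried by $[0,1)$ and (7) also holds at $a=\pi$.

*Proof.* Let $h_q(n)=\int S(q+av)e^{ian}\,da$, which is real and even in $n$. Apply Theorem 4 to the components of $\sum_{n\ge0}\sum_{y\in v^\perp}\gamma_n\psi(y)\sigma_{y+ne_1}$, where $\gamma$ and $\psi$ are finitely supported. With $\hat\psi(q)=\sum_y\psi(y)e^{iq\cdot y}$, this gives
$$M\Big|\hat\psi(0)\sum_n\gamma_n\Big|^2+\int|\hat\psi(q)|^2J(q)\,dq\ge0,\qquad J(q)=\sum_{n,n'}\bar\gamma_n\gamma_{n'}e^{i(n'-n)q_1}h_q(n+n').$$
In the axial case, $\hat\psi$ is an arbitrary trigonometric polynomial. In the diagonal case it is an arbitrary one of period $\pi$ in $b$, and $J$ has the same period. In both cases $J\ge0$ almost everywhere, since an atom at $0$ cannot compensate a negative density.

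Using countably many $\gamma$, we find that $(h_q(n+n'))_{n,n'\ge0}$ is positive semidefinite for almost every $q$. Also $h_q(n)\to0$ as $n\to\infty$. By Hamburger's theorem, $h_q(n)=\int\lambda^{|n|}\omega_q(d\lambda)$ with $\omega_q$ carried by $(-1,1)$. For $v=e_1$, reflection positivity through edges is inherited from the torus. It makes $(h_q(n+n'+1))$ positive semidefinite, so $\omega_q$ is carried by $[0,1)$. This proves (7) almost everywhere.

The logarithmic $a$-derivative of the kernel in (7) has modulus at most $2/|\sin a|$, and at most $|\cot(a/2)|$ if $\lambda\ge0$. Take $k\ne0$, say with $k_i\ne0$. Consider the directions $e_j$ for those $j$ with $k_j\ne0$, and $e_i+e_j$ for those $j$ with $k_j=0$. They form a basis, and the distributional derivatives of $S$ in these directions are bounded near $k$. So $S$ has a locally Lipschitz version away from $0$.

Now $h_q(n)$ is continuous in $q$ at every line avoiding $0$. The matrix positivity, and hence (7), extends to all such lines. $\square$

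The bounds in (6) and Lemma 7 now hold at every $k\neq0$.

Take $v=e_1$, and substitute $s=t(a)$ and $u=(1-\lambda)^2/\lambda$. Then (7) takes the form $\int_{[0,\infty]}\frac{1+u}{s+u}\,\tilde\omega_q(du)$. Evaluating at $s=1$ shows that $\tilde\omega_q$ has mass at most $T$. Let $q\to0$ and use weak compactness. For $a\neq0$ we obtain
$$S(ae_1)=f(t(a)),\qquad f(s)=f_\infty+\int_{[0,\infty)}\frac{\rho(du)}{s+u},\tag{8}$$
with $f_\infty\ge0$, $\rho\ge0$ and $f(1)\le T$. This defines the measure $\rho$ of Theorem 2.

Since $\rho(\{0\})=\lim_{s\downarrow0}sf(s)$, the bounds on $A$ in (3) follow from (6) and Lemma 7. Also $f$ is non-increasing and $f(s)\le T/s$ on $(0,4]$, so $f(s)\le dT/s$ on $(0,4d]$.

## 5. Quantitative isotropy

**Proposition 9.** If $0<\varepsilon(k)\le2$, then
$$e^{-(d-1)\varepsilon(k)}f(\varepsilon(k))\le S(k)\le e^{(d-1)\varepsilon(k)}f(\varepsilon(k)).\tag{9}$$
If $k_2,\dots,k_d$ are all nonzero, then $S$ is smooth in $k_1$, and
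$$|\partial_1^jS(k)|\le C_jT|k|^{-2-j}\qquad(j\ge0).\tag{10}$$

In the scaling limit, Qiu [Q] glues the axial and diagonal analytic continuations along circles. We glue them on the lattice itself, along complex level curves of $\varepsilon$, and this gives a rate.

Put
$$\Omega=\mathbb C\setminus\big((-\infty,-1]\cup[1,\infty)\big),\qquad\vartheta(z)=\Big|\arg\frac{1+z}{1-z}\Big|,$$
$$\mathcal X=\{(z,w)\in\Omega^2:\vartheta(z)+\vartheta(w)<\pi\}.$$
For non-real $z=re^{i\varphi}$ we have $\cot\vartheta(z)=(r^{-1}-r)/(2|\sin\varphi|)$. Consequently:

- **(X1)** $\mathcal X$ contains the bidisc $\{|z|<1,\ |w|<1\}$.
- **(X2)** If $z\notin\mathbb R$ and $0<\gamma<1$, then $(z,\gamma/z)\in\mathcal X$.

For (X2), the two cotangents have sum $\big((1-\gamma)/r+r(1/\gamma-1)\big)/(2|\sin\varphi|)>0$, so the two angles have sum less than $\pi$.

The next lemma is a form of the classical cross theorem (see [JP]).

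**Lemma 10.** Let $F$ be continuous on $(-1,1)^2$. Suppose that, whenever either variable is fixed, $F$ extends holomorphically to $\Omega$ in the other, with modulus at most $1$. Then $F$ extends holomorphically to $\mathcal X$, with modulus at most $1$.

*Proof.* Put $z=\tanh(\xi/2)$ and $w=\tanh(\zeta/2)$. Then $\Omega$ becomes the strip $|\mathrm{Im}\,\xi|<\pi$, and $\mathcal X$ becomes the tube $|\mathrm{Im}\,\xi|+|\mathrm{Im}\,\zeta|<\pi$.

Shifting the contour in either variable bounds the Fourier transform of $Fe^{-\xi^2-\zeta^2}$ at $(s,s')$ by $Ce^{-\pi\max(|s|,|s'|)}$. Fourier inversion extends $F$ to the tube, with a bound at each point that does not depend on $F$. Apply this bound to $F^n$, take $n$-th roots, and let $n\to\infty$. $\square$

*Proof of Proposition 9.* Fix $(k_3,\dots,k_d)\ne0$ and regard $S$ as a function of $(k_1,k_2)$. Adding a positive constant to $S$ preserves (7). We may therefore assume $S>0$, and let the constant tend to $0$ in the final estimates.

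**Step 1: two continuations.** For $z\in\Omega$, the number
$$1-2\lambda z+\lambda^2=\tfrac12(1+\lambda)^2(1-z)+\tfrac12(1-\lambda)^2(1+z)$$
lies in the convex cone spanned by $1\pm z$. This cone has angle $\vartheta(z)<\pi$ and contains $1$. So (7) extends holomorphically in $z=\cos a$ to $\Omega$, with values outside $(-\infty,0]$.

Apply Lemma 10 to $(\sqrt S-1)/(\sqrt S+1)$, once in axial and once in diagonal coordinates. By the maximum principle, the extensions have modulus strictly less than $1$. We obtain holomorphic functions $\Phi,\Psi$ on $\mathcal X$, with positive real part, such that
$$\sqrt{S(k_1,k_2)}=\Phi(\cos k_1,\cos k_2),\qquad\sqrt{S(a+b,a-b)}=\Psi(\cos a,\cos b)$$
for $k_1,k_2,a,b\in(0,\pi)$. By cubic symmetry, each is symmetric in its two arguments.

**Step 2: gluing along a level curve.** Fix $s=t(k_1)+t(k_2)\in(0,2]$, and put $\delta=s/4$ and $\gamma=1-\delta$. Up to symmetry, a point of this level curve is determined by
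$$p=\tfrac14t(k_1)t(k_2)\in[0,\delta^2].$$
Write $\sqrt S=Y(p)$. With $a=(k_1+k_2)/2$ and $b=(k_1-k_2)/2$, we have
$$\cos a\cos b=\gamma,\qquad(\cos a-\cos b)^2=p,\qquad\{\cos k_1,\cos k_2\}=\{\gamma\pm\sqrt{\delta^2-p}\}.$$
We claim that $Y$ extends holomorphically, with positive real part, to the disc $\mathcal D=\{|p|<2\delta\}$.

First define
$$Y_1(p)=\Psi(z_+,z_-),\qquad z_\pm=\tfrac12\big(\sqrt{p+4\gamma}\pm\sqrt p\big).$$
The principal root $\sqrt{p+4\gamma}$ is holomorphic on $\mathcal D$, and $z_+z_-=\gamma$. If $\sqrt p$ is not real, then $z_+$ is not real, and (X2) applies. If $0\le p<\delta^2$, then $z_\pm\in(0,1)$. By symmetry of $\Psi$, the expression is even in $\sqrt p$. Hence $Y_1$ is holomorphic on $\mathcal D\setminus[\delta^2,2\delta)$, and it equals $Y$ on $[0,\delta^2)$.

Next define
$$Y_2(p)=\Phi\big(\gamma+\sqrt{\delta^2-p},\ \gamma-\sqrt{\delta^2-p}\big).$$
For $0<p\le\delta^2$, both arguments lie in $(0,1)$. For $\delta^2<p<2\delta$, both have squared modulus $1-2\delta+p<1$. By (X1) and symmetry of $\Phi$, the function $Y_2$ is holomorphic on a union of small discs centred at the points of $(0,2\delta)$. It equals $Y$ on $(0,\delta^2]$.

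The upper and lower halves of this union are connected. By the identity theorem, $Y_1=Y_2$ on both. The two functions therefore glue, which proves the claim.

**Step 3: proof of (9).** For $p\in[0,\delta^2]$ we have $p/(2\delta)\le s/8$. Harnack's inequality for $\mathrm{Re}\,Y$ gives
$$\Big|\log\frac{Y(p)^2}{Y(0)^2}\Big|\le2\log\frac{1+s/8}{1-s/8}\le s.$$
So replacing $(t(k_1),t(k_2))$ by $(s,0)$ changes $S$ by a factor in $[e^{-s},e^s]$. By continuity this also holds when $(k_3,\dots,k_d)=0$. Applying it to the coordinate pairs $(1,2),\dots,(1,d)$ in turn gives (9).

**Step 4: proof of (10).** We check that $\sqrt S$ extends in $k_1$, with positive real part, to a complex disc of radius $c|k|$.

If $|k_1|\ge|k|_\infty/2$, we may take $k_1>0$ and use (7) with $\lambda\ge0$. The denominator is $(1-\lambda)^2+\lambda t(\zeta)$, and $t(\zeta)\notin(-\infty,0]$ when $0<\mathrm{Re}\,\zeta<2\pi$.

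Otherwise we may assume $k_2=|k|_\infty$. Then both numbers $(k_2\pm k_1)/2$ lie in $[k_2/4,3k_2/4]$. Since $|\cos(x+iy)|^2=1-\sin^2x+\sinh^2y$, their cosines stay in the unit disc when $k_1$ moves by at most $ck_2$. Now use $\Psi$ and (X1).

A holomorphic function with positive real part on a disc is bounded, on the disc of half the radius, by three times its modulus at the centre. Cauchy's estimates and (6) give (10). $\square$

## 6. Proof of Theorem 2

We use a standard Fourier estimate.

**(F)** *Let $\alpha>-d$. Suppose that, for each $i$, the function $R$ on $\mathbb B$ is smooth on almost every line parallel to $e_i$, with $|\partial_i^jR|\le C_jB|k|^{\alpha-j}$ for all $j\ge0$. Then $\check R(x)=\int e^{ik\cdot x}R\,dk$ satisfies $|\nabla_v^n\check R(x)|\le C_{n,\alpha}B|x|^{-d-\alpha-n}$.*

To see this, split $(e^{ik\cdot v}-1)^nR$ into smooth dyadic pieces supported on $|k|\asymp r$. Integrate by parts $j$ times in a direction $i$ with $|x_i|=|x|_\infty$. Each piece contributes at most $CBr^{d+\alpha+n}\min(1,(r|x|)^{-j})$. Sum over dyadic $r$, with $j>d+\alpha+n$.

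Applying (F) to (10) gives $|G(x)-M|\le CT|x|^{2-d}$.

The error in (2) is $E=\check R$, where $R=S-f\circ\varepsilon+f_\infty$. By (6), (9) and the bounds on $f$,
$$|R|\le CT\quad\text{on }\mathbb B\setminus\{0\}.$$
By (8), $|f^{(j)}(s)|\le j!\,f(s)s^{-j}$. Together with (10) and cubic symmetry, this gives $|\partial_i^JR|\le C_JT|k|^{-2-J}$ for every $J$.

The Landau–Kolmogorov inequality on an interval of length $r\asymp|k|$ now gives, for $j<J$,
$$r^j|\partial_i^jR(k)|\le C_J\Big(\|R\|+\|R\|^{1-j/J}\big(r^J\|\partial_i^JR\|\big)^{j/J}\Big)\le C_JT|k|^{-2j/J}.$$
Here the norms are suprema over that interval. Taking $J\ge2j/\eta$, we can apply (F) with $\alpha=-\eta$. This proves (2).

The expansion of $g_u$ in walks shows that $0\le g_u\le\frac{2d}{2d+u}\,g$, and that $g_u$ decays exponentially for each $u>0$. Since $\int\rho(du)/(1+u)<\infty$, dominated convergence gives
$$\frac1{g(x)}\int g_u(x)\,\rho(du)\longrightarrow\rho(\{0\}).$$
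As $E(x)=o(|x|^{2-d})$, the limit in (3) follows. The bounds on $A$ were proved after (8). $\square$

## 7. Proof of Theorem 3

Throughout, $N\ge2$, $v\in\mathcal V$ and $v\cdot x\ge0$. It suffices to prove $G(x)>G(x+v)$. Iterating this inequality towards infinity in a coordinate direction gives $G(x+v)>M$. The statement about $\min_xG_L$ then follows from Theorem 1, by passing to convergent subsequences.

### Case (a)

First, for every $u\ge0$,
$$g_u(x)>g_u(x+v).\tag{11}$$
Indeed, $F(y)=g_u(y-x)-g_u(y-x-v)$ is odd under the lattice reflection exchanging $x$ and $x+v$, and it vanishes at infinity. It solves $(u-\Delta)F=\delta_x$ in the open half-space containing $x$. By the maximum principle it is positive in that half-space, which contains $0$.

Next, suppose that a function $F$ has cubic symmetry, and that $|\nabla_v^nF(y)|\le B|y|^{-\alpha-n}$ for $n=1,2$ and large $|y|$, where $\alpha>0$. Then for large $|x|$,
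$$|\nabla_vF(x)|\le C_\alpha B\,(1+v\cdot x)\,|x|^{-\alpha-2}.\tag{12}$$
This is immediate if $v\cdot x\ge|x|/4$. Otherwise, symmetry gives $\nabla_vF(\theta_0x-v)=-\nabla_vF(x)$. So $2\nabla_vF(x)$ is a telescoping sum of at most $2v\cdot x+1$ second differences, taken at points of norm at least $|x|/2$. This proves (12).

Let $\chi$ be a smooth cutoff supported in the unit ball and equal to $1$ near $0$. Then (F) applies to $1/\varepsilon-\chi/|k|^2$ with $\alpha=0$. The Fourier transform on $\mathbb R^d$ of $(1-\chi)/|k|^2$ decays faster than any power. Hence (12) applies to $g(x)-a_d|x|^{2-d}$ with $\alpha=d$. Since $|x+v|^2-|x|^2=2v\cdot x+|v|^2$, we obtain
$$g(x)-g(x+v)\ge c\,(1+v\cdot x)|x|^{-d}\qquad(|x|\ge C).$$

Now use (2) with $\eta=1$. Discard the part $u>0$ of the integral by (11), and apply (12) to $E$ with $\alpha=d-1$. By (3), $A\ge TM/2$. So for $|x|\ge C$,
$$G(x)-G(x+v)\ge T\,(1+v\cdot x)\,|x|^{-d}\Big(cM-\frac C{|x|}\Big).$$
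This proves (a).

### Cases (b) and (c)

In both cases $M\ge1-Tg(0)$ is bounded below; in (b) we take $T_0\le1/(2g(0))$. By (a), only a finite set of sites remains, and it depends only on $d$ and, in case (c), on $\tau$. By (11), $g(x)-g(x+v)\ge c_0>0$ on this set.

Suppose that $S=A'/\varepsilon+W$, with $A'\ge T/4$ and $|W|\le T/\varepsilon$. Then on this set
$$G(x)-G(x+v)\ge\frac{c_0T}4-2\int|W|.$$
Splitting the integral at $|k|=r\le1$ gives
$$\int|W|\le CTr+Cr^{-4}\int\varepsilon^2|W|.$$
So it suffices to find such an $A'$ for which $T^{-1}\int\varepsilon^2|W|$ tends to $0$ uniformly, as $T\to0$ in case (b) and as $N\to\infty$ in case (c).

Let $P_x$ be the orthogonal projection onto $\sigma_x^\perp$, and put
$$H_x=\sum_{y\sim x}\sigma_y,\qquad w_x=(N-1)\sigma_x-\beta P_xH_x,\qquad T'=\frac{N-1}\beta.$$
The DLR equation and integration by parts on the sphere give $\langle Fw_x\rangle=\langle\mathrm{grad}_{\sigma_x}F\rangle$ for smooth local $F$. Therefore
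$$\begin{aligned}
\langle w_x\cdot\sigma_y\rangle&=(N-1)\,\mathbf 1_{x=y},\\
\langle|w_x|^2\rangle&=(N-1)^2+2d\beta(N-1)G(e_1),\\
\langle w_x\cdot w_y\rangle&=-\beta\big(N-2+\langle(\sigma_x\cdot\sigma_y)^2\rangle\big)\mathbf 1_{x\sim y}\qquad(x\ne y).
\end{aligned}\tag{13}$$

**Case (b).** Take $A'=T'M\ge T/4$. By Lemma 7 and (6), $0\le W\le T/\varepsilon$.

Since $|w_0|^2=(N-1)^2+\beta^2|P_0H_0|^2$, (13) gives $\langle|P_0H_0|^2\rangle\le2dT'$. The component of $\Delta\sigma_0=H_0-2d\sigma_0$ along $\sigma_0$ is $-\frac12\sum_{y\sim0}|\sigma_y-\sigma_0|^2$. By the exponential bound in (4), its second moment is at most $CN^2/\beta^2=CT^2$. Hence
$$\int\varepsilon^2S=\langle|\Delta\sigma_0|^2\rangle\le2dT'+CT^2.$$
Since $\int\varepsilon=2d$ and $1-M\le Tg(0)$,
$$\int\varepsilon^2|W|\le2dT'(1-M)+CT^2\le CT^2.$$
This proves (b).

**Case (c).** Take $A'=T$, so that $-T/\varepsilon\le W\le0$. Put
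$$I=\int\varepsilon S=2d(1-G(e_1))\le T,\qquad\kappa=\frac{1-\langle(\sigma_0\cdot\sigma_{e_1})^2\rangle}{N-1}.$$
Then $0\le2d\kappa\le2I/(N-1)$. By (13), the spectral density of the field $w$ is
$$S_w=\beta(N-1)\big[T'-I+2d\kappa+(1-\kappa)\varepsilon\big]\le\beta(N-1)(\varepsilon+b),$$
where $b=\max\{0,\ T'-I+2T/(N-1)\}$.

The cross-spectral density of $\sigma$ and $w$ is the constant $N-1$. Positivity of the joint spectral measure gives $SS_w\ge(N-1)^2$, and so $S\ge T'/(\varepsilon+b)$. Multiplying by $\varepsilon$ and integrating, we get
$$T'-I\le T'b\int\frac1{\varepsilon+b}\le\tau g(0)\,b.$$
It follows that
$$b\le\frac{2T}{(N-1)(1-\tau g(0))}.$$
Finally,
$$\int\varepsilon^2|W|\le4d\,(T-I)\le4d\Big(\frac TN+b\Big)\le\frac{C_\tau T}N.$$
This proves (c). $\square$
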